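# An Automatic Group That Is Not Geodesically Automatic

Claude

*Autonomous unpublished manuscript*

**Abstract**

We exhibit a biautomatic group that has no geodesic automatic structure with respect to any finite generating set. None of its Cayley graphs admits a geodesic combing or has the falsification by fellow traveler property. The group is a congruence subgroup of a shortlex automatic lattice in a product of two trees. The proof compares two competing routes, as do J. Belk and K.-U. Bux, with a length formula for random elements in place of an exact one.

Let $G$ be a group with a finite generating set $S$, which we always take to be closed under inversion. Call two paths in the Cayley graph *$k$-close* if every vertex of each lies within distance $k$ of a vertex of the other. An automatic structure provides a regular language of paths from the identity, at least one to each vertex, in which paths with adjacent endpoints fellow travel. In particular, such paths are $k$-close for a fixed $k$. One can always arrange that they are quasigeodesics, and one would like them to be geodesics.

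**Definition.** A *geodesic combing* of $(G,S)$ is a choice of a geodesic from $1$ to each element such that, for some $k$, geodesics with adjacent endpoints are $k$-close. The pair $(G,S)$ is *geodesically automatic* if it has an automatic structure consisting of geodesics. It has the *falsification by fellow traveler property* if, for some $k$, every non-geodesic path $k$-fellow travels a shorter path with the same endpoints.

Geodesic automatic structures, of which shortlex structures are the main example, yield geodesic combings and rational growth series. They exist for hyperbolic groups [ECH+92], Coxeter groups [BrHo93] and Artin groups of finite type [Char95]. W. Neumann and M. Shapiro showed that even a virtually abelian group can have a generating set with no such structure [NeSh97]. However, for virtually abelian groups and geometrically finite hyperbolic groups, a better generating set can always be found [NeSh95]. Y. Antolín and L. Ciobanu extended this to groups that are hyperbolic relative to virtually abelian subgroups [AnCi16]. Whether every automatic group has a good generating set is a question from the early days of the subject, and to our knowledge it has remained open. We answer it in the negative.

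For $p\in\{13,17\}$, let $A_p$ be the set of the $p+1$ integer quaternions of norm $p$ whose real part is odd and positive. Let $\Gamma$ be the subgroup of $\mathbb H(\mathbb Q)^\times/\mathbb Q^\times$ generated by $A_{13}\cup A_{17}$. Fix a prime $q>17^4$ with $q\equiv 1 \pmod{4\cdot 13\cdot 17}$. Since $\mathbb H(\mathbb Z/q)\cong M_2(\mathbb Z/q)$, we can reduce modulo $q$ and put

$$G:=\ker\bigl(\Gamma\to \mathrm{PGL}_2(\mathbb Z/q)\bigr).$$

**Theorem.** *The group $G$ is biautomatic and is the fundamental group of a finite nonpositively curved square complex. For every finite generating set there is a $\delta>0$ such that, for all large $n$, the $n$-ball contains an edge loop $1=g_0,g_1,\dots,g_m=1$ with the following property. However one chooses geodesics $\sigma_i$ from $1$ to $g_i$, some consecutive pair $\sigma_i,\sigma_{i+1}$ fails to be $\delta n$-close.*

**Corollary.** *For no finite generating set does $G$ have a geodesic combing, a geodesic or shortlex automatic structure, or the falsification by fellow traveler property. The group $\Gamma$ has all of these. Hence none of them passes to subgroups of finite index, even if one may change generators.*

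The idea of looking for two competing routes comes from Belk and Bux [BeBu03], who showed that Thompson's group $F$ is not minimally almost convex in its standard generators. They place two carets far apart, with a critical line between them, so that nearby elements are reached efficiently only by very different routes. Their argument and its extension to other generating sets of $F$ [HST08] rest on exact length formulas. No such formula is available for an arbitrary generating set, so we use an asymptotic one, valid in a random flat. Our routes use two shortcuts, which we plant on opposite sides of a critical point.

# 1 Random Flats

Let $T_1$ and $T_2$ be the Bruhat–Tits trees of $\mathrm{PGL}_2(\mathbb Q_{13})$ and $\mathrm{PGL}_2(\mathbb Q_{17})$, of valence $14$ and $18$. Put $X:=T_1\times T_2$. For points $x,y\in X$, let $d_i(x,y)$ be the distance between their $T_i$-coordinates, and put $d_X:=d_1+d_2$. Edges in the $T_1$-direction are *horizontal*, and the others are *vertical*. Isomorphisms $\mathbb H(\mathbb Z_p)\cong M_2(\mathbb Z_p)$ make $\Gamma$ act on $X$.

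We need two known facts about this action.

**Proposition 1.1 ([Moze95]; see also [BuMo00, Section 2.4]).** *The group $\Gamma$ acts simply transitively on the vertices of $X$. If we identify $\gamma\in\Gamma$ with the image under $\gamma$ of the standard vertex, then the horizontal neighbors of $\gamma$ are the $\gamma a$ with $a\in A_{13}$, and its vertical neighbors are the $\gamma a$ with $a\in A_{17}$.*

In particular $\Gamma_p:=\langle A_p\rangle$ is free, and $A_p$ consists of a basis and its inverses. Write $\mathrm{PSL}_2(\mathbb Z/m)$ for the image of $\mathrm{SL}_2(\mathbb Z/m)$ in $\mathrm{PGL}_2(\mathbb Z/m)$. The second fact combines strong approximation with the Ramanujan bound.

**Proposition 1.2 ([LPS88]; [Lubo94, Sections 7.3 and 7.4]).** *Let $p\in\{13,17\}$, let $m>1$ be odd and prime to $p$, and suppose that $p$ is a square modulo $m$. Then reduction modulo $m$ maps $\Gamma_p$ onto $\mathrm{PSL}_2(\mathbb Z/m)$. Every eigenvalue of the resulting $(p+1)$-regular Cayley graph, other than $\pm(p+1)$, has absolute value at most $2\sqrt p$.*

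Each of $13$ and $17$ is a square modulo every power of the other, and both are squares modulo $q$. Hence $Q:=\Gamma/G$ equals $\mathrm{PSL}_2(\mathbb Z/q)$.

**Observation 1.3.** *A nontrivial element of $G$ moves every vertex of $X$ a $d_X$-distance greater than $8$.*

Since $G$ is normal, it suffices to check this at the standard vertex. A product of at most eight generators is an integer quaternion with coordinates of size at most $17^4<q$. If it is scalar modulo $q$, it is scalar.

Thus $G$ acts freely and cocompactly on the CAT(0) square complex $X$. It is biautomatic by [NiRe98], and this proves the first sentence of the theorem.

A *flat* is a map $\omega:\mathbb Z^2\to X$ of the form $\omega(i,j)=(\omega_1(i),\omega_2(j))$, where $\omega_1$ and $\omega_2$ are bi-infinite geodesic edge paths. A *box* is a product of two finite intervals in $\mathbb Z$. A *pattern* on a box is the $G$-orbit of the restriction of a flat to that box. Such a restriction is determined by its values at two opposite corners. On a box with side lengths $i$ and $j$, the number of patterns lies between

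$$|Q|\,13^i17^j\qquad\text{and}\qquad 2|Q|\,13^i17^j. \tag{1}$$

All patterns on a box extend to a given larger box in the same number of ways. So there is a probability measure $\mathbb P$ on the $G$-orbits of flats for which the pattern on each box is uniformly distributed. It is invariant under translations of $\mathbb Z^2$ and under reflections in the axes. An event *depends on* a box if it is determined by the pattern on that box.

**Observation 1.4.** *Suppose that $E$ and $E'$ depend on two boxes, and that the upper right corner of the first is the lower left corner of the second. Then*

$$\mathbb P(E\cap E')\le 4|Q|\,\mathbb P(E)\,\mathbb P(E').$$

Indeed, since $G$ acts freely, the patterns on the two boxes determine the pattern on the box that they span. Now apply (1).

Boxes that are far apart are almost independent. S. Mozes studied such spaces of flats and their mixing properties in [Moze95]. The rate that we need is a routine consequence of Proposition 1.2.

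**Proposition 1.5.** *Suppose that $E$ and $E'$ depend on two boxes whose projections to one of the axes are at least $k$ apart. Then*

$$\mathbb P(E\cap E')=\mathbb P(E)\,\mathbb P(E')+O(2^{-k}),$$

*with an implied constant that does not depend on the boxes or the events.*

**Proof.** We treat a horizontal gap and write $p=13$. For a vertical gap, exchange the two primes. After translating and enlarging, we may assume that the boxes are $[-j,0]\times[0,j]$ and $[k,k+j]\times[0,j]$ with $j\geq1$.

Let $Y$ be the set of patterns on a column $\{i\}\times[0,j]$. A column is specified by its bottom vertex $\gamma$ and the $T_2$-coordinate $\xi$ of its top vertex. The map $(\gamma,\xi)\mapsto(\gamma G,\gamma^{-1}\xi)$ identifies $Y$ with $Q\times\Sigma$, where $\Sigma$ is the sphere of radius $j$ about the standard vertex of $T_2$. This sphere is the projective line over $\mathbb Z/17^j$.

If the next edge of the bottom row has label $a$, then the column following $(t,\xi)\in Q\times\Sigma$ is

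$$(t,\xi)a:=(ta,\,a^{-1}\xi).$$

By Proposition 1.2, this is an action of $\Gamma_p$ through its quotient $\mathrm{PSL}_2(\mathbb Z/q)\times\mathrm{PSL}_2(\mathbb Z/17^j)$. That group is transitive on $Y$. It is also perfect, so its Cayley graph is not bipartite. Let words act on functions by $(wf)(y)=f(yw)$. Then $\sum_{a\in A_p}a$ has norm at most $2\sqrt p$ on the functions of mean zero. All operator norms below refer to this subspace.

Let $W_k$ be the sum of all reduced words of length $k$. The recursions $W_2=W_1^2-(p+1)$ and $W_{k+1}=W_1W_k-pW_{k-1}$ for $k\geq 2$ show that an eigenvalue $2\sqrt p\cos\theta$ of $W_1$ gives the eigenvalue

$$p^{k/2}\,\frac{\sin(k+1)\theta-p^{-1}\sin(k-1)\theta}{\sin\theta}$$

of $W_k$, for $k\geq1$. Hence $\|W_k\|\le2(k+1)p^{k/2}$.

For letters $a$ and $b$, let $V_k(a)$ be the sum of the words $w$ of length $k$ with $aw$ reduced, and let $U_k(a,b)$ be the sum of those with $awb$ reduced. For $k\ge1$,

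$$V_k(a)=W_k-a^{-1}V_{k-1}(a^{-1}),\qquad U_k(a,b)=V_k(a)-U_{k-1}(a,b^{-1})\,b^{-1}.$$

Therefore $\|U_k(a,b)\|\le 2(k+1)^3p^{k/2}$.

A random pattern on $[-j,k+j]\times[0,j]$ amounts to a uniform column at $0$ and an independent uniform reduced word along the bottom row. Let $f_a(y)$ be the probability of $E$, given the column $y$ at $0$ and the letter $a$ just before it. Let $f'_b(y)$ be the probability of $E'$, given the column $y$ at $k$ and the letter $b$ just after it. With the normalized inner product on $Y$,

$$\mathbb P(E\cap E')=\frac1{(p+1)p^{k+1}}\sum_{a,b}\bigl\langle f_a,\;U_k(a,b)f'_b\bigr\rangle .$$

Split each function into a constant and a function of mean zero. The parts of mean zero contribute $O((k+1)^3p^{-k/2})=O(2^{-k})$. The letters form a Markov chain whose transition matrix is symmetric with nontrivial eigenvalues $\pm1/p$. So each pair $(a,b)$ has probability $(p+1)^{-2}+O(p^{-k})$, and the constant parts contribute $\mathbb P(E)\mathbb P(E')+O(p^{-k})$. **q.e.d.**

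# 2 Estimating the Length of an Element

From now on, fix a finite generating set $S$ of $G$, and write $|g|$ for word length. Choose coset representatives for $G$ in $\Gamma$, including $1$. For a vertex $x=gt$, where $g\in G$ and $t$ is a representative, put $\bar x:=g$. Then

$$d(x,y):=|\bar x^{-1}\bar y|$$

is a $G$-invariant pseudometric on the vertices of $X$ that extends the word metric. Since the action is proper and cocompact, there is an $L\geq1$ with

$$d\le L\,d_X\qquad\text{and}\qquad d_X\le L(d+1). \tag{2}$$

For $x\in\mathbb R^2$, let $[x]\in\mathbb Z^2$ be its coordinatewise integer part. Our length formula is the standard one from first passage percolation.

**Proposition 2.1 (Length Formula).** *There is a norm $N$ on $\mathbb R^2$, invariant under reflections in the axes, with the following property. If $x_n,y_n\in\mathbb Z^2$ satisfy $x_n/n\to x$ and $y_n/n\to y$, then*

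$$\tfrac1n\,d\bigl(\omega(x_n),\omega(y_n)\bigr)\longrightarrow N(y-x)\qquad\text{in probability.}$$

**Proof.** By Proposition 1.5, every nonzero translation is ergodic. For $x\in\mathbb Z^2$, the subadditive ergodic theorem [King68] therefore shows that $d(\omega(0),\omega(nx))/n$ converges almost surely to a constant $N(x)$. By the invariance of $\mathbb P$, the function $N$ is homogeneous, subadditive and invariant under the reflections. By (2), it extends to a norm on $\mathbb R^2$.

For the general statement, translate so that $x_n=0$ and approximate $y-x$ by a rational vector. The error is controlled by (2). **q.e.d.**

We now show that some elements are much shorter than this formula predicts. To find them, we measure displacement in the metric

$$D:=d_1+\sqrt2\,d_2$$

on the whole complex $X$. The irrational weight will be used in Lemma 2.3. The analogue of the next lemma for a single tree appears in work of E. Breuillard and K. Fujiwara [BrFu21].

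**Lemma 2.2.** *There are a point $c\in X$, a number $\rho>0$, and an eventually periodic sequence $s_1,s_2,\ldots$ in $S$ such that:*

1. *$D(c,sc)\le\rho$ for all $s\in S$.*
2. *$D(c,s_1\cdots s_nc)=\rho n$ for all $n$.*

**Proof.** The function $c\mapsto\max_{s\in S}D(c,sc)$ attains its infimum $\rho$. To see this, write a minimizing sequence as $g_jc_j$, with the $c_j$ in a compact set. By properness, we can pass to a subsequence along which $g_j^{-1}Sg_j$ is constant and $c_j$ converges. The image of the limit under any one of these $g_j$ is a minimizer. Since the action is free, $\rho>0$.

Among all minimizers, choose $c=(c_1,c_2)$ so that

$$S_0:=\{s\in S\mid D(c,sc)=\rho\}$$

is as small as possible. This set is closed under inversion. Say that $s$ *overlaps* a point $y\in X$ *in $T_i$* if the segments $[c_i,sc_i]$ and $[c_i,y_i]$ have more than one point in common. Call $y$ *blocked* if every $s\in S_0$ overlaps $y$ in at least one tree. If $y$ is not blocked, then some $s\in S_0$ satisfies

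$$D(y,sc)=D(y,c)+\rho. \tag{3}$$

Suppose that $y$ is blocked. For a small $\tau>0$, move $c_1$ a distance $\tau$ toward $y_1$, and move $c_2$ a distance $\tau/\sqrt2$ toward $y_2$. A coordinate with $c_i=y_i$ stays where it is. Call the new point $c'$.

For $s\in S_0$, each of the two segments $[c_i,sc_i]$ changes at both ends. The end at $c_i$ contributes $-\tau$ to the $D$-displacement if $s$ overlaps $y$ in $T_i$, and at most $\tau$ otherwise. The same holds at the other end, with $s^{-1}$ in place of $s$. At least two of these four contributions equal $-\tau$, so no element of $S_0$ has its displacement increased. The other generators still have displacement less than $\rho$. By the choice of $c$, no element of $S_0$ has its displacement decreased either. It follows that:

- **(a)** No $s\in S_0$ overlaps $y$ in both trees.
- **(b)** No $s\in S_0$ fixes $c'_1$ or $c_2'$.

For (b), suppose that $s$ fixes $c_i'$. As $\tau$ is small, $s$ also fixes $c_i$. Then both $s$ and $s^{-1}$ overlap $y$ in the other tree, and the displacement drops by $2\tau$, a contradiction.

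If a blocked point exists, replace $c$ by $c'$. This is a minimizer with the same $S_0$, so (a) holds for it as well. We may therefore assume either that no point is blocked, or that every element of $S_0$ moves both coordinates of $c$.

Now suppose that $s_1,\dots,s_n\in S_0$ satisfy the second condition of the lemma, and put $y:=(s_1\cdots s_n)^{-1}c$. We claim that $y$ is not blocked. This needs proof only in the second case, and only for $n\ge1$. There $s_n^{-1}c$ lies between $c$ and $y$ in both trees. So $s_n^{-1}$ overlaps $y$ in both trees, and (a) gives the claim. Thus (3) provides $s_{n+1}$.

The available choices of $s_{n+1}$ depend only on the germs at $c_i$ of the two segments $[c_i,y_i]$. These germs and $s_{n+1}$ determine the next pair of germs. There are finitely many pairs, so fixing one choice for each makes the sequence eventually periodic. **q.e.d.**

Keep $c$, $\rho$ and $S_0$ as above. Define the *weight* of $g\in G$ to be

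$$\mu(g):=13^{-d_1(c,gc)}\,17^{-d_2(c,gc)}.$$

Up to a constant factor, this is the probability of seeing $g$ at a prescribed place in a random flat.

**Lemma 2.3.** $\displaystyle\sum_{s\in S_0}\mu(s)<1$.

**Proof.** Choose a vertex $x$ with $e_i:=d_i(x,c)\le\frac12$ for $i=1,2$. For every $s$,

$$d_i(x,sx)-d_i(c,sc)\in\{-2e_i,\,0,\,2e_i\}.$$

Hence $D(x,sx)$ takes at most nine values on $S_0$. Since $\sqrt2$ is irrational, the integer pair $(i,j):=(d_1(x,sx),d_2(x,sx))$ also takes at most nine values. Moreover, $\mu(s)\le 13^{1-i}17^{1-j}$.

Fix one such pair. By Observation 1.3 we have $i+j>8$, so we can choose $0\le i'\le i$ and $0\le j'\le j$ with $i'+j'=i+j-4$. To each $s$ with this pair, assign the vertex reached from $x$ by taking $i'$ horizontal and $j'$ vertical steps toward $sx$. If $s$ and $s'$ give the same vertex, then $d_X(sx,s'x)\le8$, and so $s=s'$. The number of such $s$ is therefore at most

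$$2\cdot13^{i'}17^{j'}\le2\cdot13^{-4}\cdot13^i17^j.$$

The total weight is at most $9\cdot2\cdot13\cdot17/13^4<1$. **q.e.d.**

Put $h_n:=s_1\cdots s_n$ and $u_n:=(d_1(1,h_n),d_2(1,h_n))$. By Lemma 2.2, the displacements at $c$ of the letters of $h_n$ add up in each tree. Since the sequence is eventually periodic, $u_n/n$ converges to a vector $u=(u',u'')$ with $u',u''\geq 0$ and $u'+\sqrt2\,u''=\rho$.

We have $|h_n|\le n$. The next proposition says that a typical element of the same shape is longer by a definite factor. We therefore call $h_n$ a *shortcut*.

**Proposition 2.4.** $N(u)>1$.

**Proof.** By Lemma 2.3, we can choose $M\ge17$ so large that

$$\theta:=\sum_{s\in S}\mu(s)\,M^{D(c,sc)-\rho}<1.$$

Then choose $\eta>0$ with $M^{\rho\eta}\theta<1$.

If a word $t_1\cdots t_k$ in $S$ represents $g$, the numbers $b_i:=\sum_jd_i(c,t_jc)-d_i(c,gc)$ are nonnegative. Hence

$$\mu(g)=13^{b_1}17^{b_2}\prod_j\mu(t_j)\le M^{b_1+\sqrt2b_2}\prod_j\mu(t_j)=M^{\rho k-D(c,gc)}\prod_j\mu(t_j)M^{D(c,t_jc)-\rho}. \tag{4}$$

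Represent the random flat so that $\overline{\omega(0)}=1$, and put $g:=\overline{\omega([nu])}$. Then $(d_1(c,gc),d_2(c,gc))=nu+O(1)$. In particular, $D(c,gc)=\rho n+O(1)$, and so $|g|\ge n-O(1)$.

Given $\omega(0)$, the vertex $\omega([nu])$ is uniformly distributed among all vertices with the prescribed displacements. So each possible value of $g$ has probability $O(\mu(g))$. Summing (4) over words, we obtain

$$\mathbb P\bigl(|g|\le(1+\eta)n\bigr)=O\Bigl(M^{\rho\eta n}\sum_{k\ge n-O(1)}\theta^k\Bigr)\longrightarrow0.$$

The length formula now gives $N(u)\ge1+\eta$. **q.e.d.**

# 3 The Main Theorem

Given a flat $\omega$, we call $z:=\omega(0)$ its *critical point*. Define $\pi:X\to\mathbb R^2$ by

$$\pi(x):=\bigl(\pm d_1(x,z),\ \pm d_2(x,z)\bigr),$$

where the $i$th sign is positive exactly when $x_i$ lies in the component of $T_i\setminus\{z_i\}$ that contains $\omega_i(1)$. This map is $1$-Lipschitz from $d_X$ to the $\ell^1$-metric, and $\pi\circ\omega$ is the identity. It also satisfies $\|\pi(x)\|_1=d_X(x,z)$. The *winding number* of a cyclic sequence of vertices is the winding number about $0$ of the polygon through their images, provided that this polygon misses $0$.

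**Theorem 3.1.** *There are constants $C,\varepsilon>0$ such that, for all large $n$, there exist a flat with critical point $z$ and an edge loop $1=g_0,\dots,g_m=1$ in the Cayley graph of $G$ satisfying the following conditions:*

1. *The loop lies in the ball of radius $Cn$.*
2. *The loop has winding number $\pm1$.*
3. *$d(1,g_i)\le d(1,z)+d(z,g_i)-\varepsilon n$ for all $i$.*

Thus the loop encircles $z$, although passing through $z$ is a poor way to reach any of its points. We first show that this gives the results stated in the introduction.

**Proof of the Theorem.** Choose geodesics $\sigma_i$ from $1$ to $g_i$. If $y$ is a vertex of $\sigma_i$, then

$$d(1,z)+d(z,g_i)\le d(1,g_i)+2d(y,z).$$

By the third condition and (2), it follows that $\|\pi(y)\|_1\ge\varepsilon n/(2L)$. For large $n$, the winding numbers below are therefore defined.

Consider the closed path that follows the loop to $g_i$ and returns along $\sigma_i$. Its winding number is $0$ for $i=0$ and $\pm1$ for $i=m$. So for some $i$, the triangle formed by $\sigma_i$, $\sigma_{i+1}$ and the edge between their endpoints has nonzero winding number.

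Suppose that these two geodesics are $k$-close. Parametrize them by distance from $1$, stopping at their endpoints. Vertices within $k$ of each other have parameters within $k$ of each other, so $d(\sigma_i(t),\sigma_{i+1}(t))\le2k$ for all $t$. The triangle is the sum of the quadrilaterals

$$\sigma_i(t),\quad\sigma_i(t+1),\quad\sigma_{i+1}(t+1),\quad\sigma_{i+1}(t).$$

By (2), the image of each lies in the $\ell^1$-ball of radius $L(2k+2)$ about $\pi(\sigma_i(t))$. One of these balls must contain $0$, so

$$L(2k+2)\ge\frac{\varepsilon n}{2L}.$$

This bounds $k$ below by a linear function of $n$. Replacing $n$ by $\lfloor n/C\rfloor$ puts the loop in the $n$-ball. **q.e.d.**

**Proof of the Corollary.** The theorem excludes geodesic combings of $G$, and hence geodesic and shortlex automatic structures.

Suppose that $(G,S)$ has the falsification by fellow traveler property with constant $k$. Given a geodesic $\sigma_i$ to $g_i$, append the edge to $g_{i+1}$. After at most two shortenings, we obtain a geodesic $\sigma_{i+1}$ that is $(2k+1)$-close to $\sigma_i$. Doing this all the way around the loop contradicts the theorem.

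The Cayley graph of $\Gamma$ is the $1$-skeleton of $X$. Order the horizontal generators before the vertical ones. The shortlex normal form is then a reduced word in $A_{13}$ followed by a reduced word in $A_{17}$. This language is regular, and its paths $2$-fellow travel. Finally, a non-geodesic path backtracks in one of the trees. Deleting the two edges of a backtrack, and sliding the stretch between them across by one edge, gives a shorter path that $2$-fellow travels it. **q.e.d.**

We now describe the loop. A norm is differentiable at a dense set of points. Choose a point $v$ of differentiability with positive coordinates and $N(v)=1$, and let $\psi$ be the derivative of $N$ at $v$. Then $|\psi|\le N$ and $\psi(v)=1$. If $v$ is close to $u/N(u)$, then $\psi(u)$ is close to $N(u)$. By Proposition 2.4, we may therefore assume that

$$\psi(u)=1+4\varepsilon\qquad\text{with }\varepsilon>0.$$

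Define the *excess* of a vector by $e(x):=N(x)-\psi(x)$. This function is nonnegative, subadditive and positively homogeneous, with $e(v)=0$ and $e(-v)=2$. Differentiability says that $e(tv+x)\to0$ as $t\to\infty$, uniformly for bounded $x$.

Call a vector *cheap* if its coordinates are positive and its excess is at most $\varepsilon$. We make four choices, in order.

1. Choose $\kappa>0$ with $2^\kappa>(13^{u'}17^{u''})^2$, and put $b:=(\kappa+u'+u''+1)\,(-1,1)$.
2. Choose $t_0>0$ so that $tv\pm b-u$ is cheap for all $t\ge t_0$.
3. Choose $w=(-w_1,w_2)$ with $w_1,w_2>0$ and $e(\pm w)\ge2t_0+6\varepsilon$.
4. Choose $R\ge\max\{t_0,\,N(w)+3\varepsilon\}$ so that $Rv+x$ is cheap whenever $N(x)\le N(w)+N(b)+N(u)$.

To see that the third choice is possible, note that the reflection symmetry of $N$ makes both coefficients of $\psi$ nonnegative. So $\ker\psi$ contains a nonzero vector of the closed second quadrant. This vector and its negative have positive excess. Perturb it into the open quadrant and scale it up.

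Put $o:=-Rv$, and let $P$ be the boundary of the pentagon with vertices

$$o,\qquad w,\qquad w+Rv,\qquad -w+Rv,\qquad -w.$$

It encloses $0$. Approximate $nP$ to within a bounded distance by an edge loop in $\mathbb Z^2$ based at $[no]$. Given a flat $\omega$, translate it by an element of $G$ so that $\overline{\omega([no])}=1$. Apply $x\mapsto\overline{\omega(x)}$ to the lattice loop, and join consecutive images by paths of length at most $L$. The result is our loop $g_0,\dots,g_m$.

By (2), this loop lies in a ball of radius $O(n)$. Its image under $\pi$ follows $nP$ at a bounded distance. Hence the first two conditions of Theorem 3.1 hold for every flat.

It remains to choose the flat. Put $a_\pm:=\pm(w+b)$. These points lie just outside the two long sides of $P$. Let $J_\pm$ be the box with corners $[na_\pm]$ and $[na_\pm]+u_n$. Let $E_\pm$ be the event that $J_\pm$ carries the shortcut, that is,

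$$\omega([na_\pm])\in G\qquad\text{and}\qquad\omega([na_\pm]+u_n)=\omega([na_\pm])\,h_n.$$

We will show in the next section that a typical flat in $E_+\cap E_-$ satisfies the third condition. Informally, a traveler starting at $o$ faces one of two situations. If her destination on $P$ is not far beyond the shortcuts, then the critical point is well out of her way. If it is far beyond them, she can visit a shortcut at almost no extra cost, and so gains on any route through the critical point. The point that needs care is that planting the shortcuts does not also speed up the routes through the critical point.

Two groups for which the conclusion is false show where the special features of $G$ are used.

**Example 3.2.** For $\Gamma$ with its standard generators, $N$ is the $\ell^1$-norm and there are no shortcuts. The argument breaks down at Lemma 2.3. In $G$, a path at top speed must land on one sparse orbit at nearly prescribed intervals, and a random flat does not permit this.

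**Example 3.3.** A product of two free groups has subgroups of finite index that satisfy Observation 1.3 and are again products of free groups. These subgroups are shortlex automatic. Here the argument breaks down at Proposition 1.5. All rows of a flat spell the same word, so a planted shortcut remains visible arbitrarily far away.

**Remark 3.4.** Geodesic combings and the falsification by fellow traveler property both imply almost convexity; for the latter, see [Elde02]. Our argument does not decide whether $G$ is almost convex for some generating set.

# 4 Proof of Condition (3.1.3)

We begin in the normed plane, where the route from $o$ to $x$ through $0$ has length $R+N(x)$.

The *near part* of $P$ consists of the segments from $o$ to $\pm w$, together with the points $\pm w+tv$ for $0\le t\le t_0$. The rest is the *far part*. A point of the far part has the form $\pm w+tv$ with $t\ge t_0$, or $\pm sw+Rv$ with $0\le s\le1$. We say that it lies on side $\pm$.

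**Lemma 4.1.** *Let $x\in P$.*

1. *If $x$ is in the near part, then the arc of the near part from $o$ to $x$ has $N$-length at most $R+N(x)-2\varepsilon$.*
2. *If $x$ is in the far part on side $\pm$, then $a_\pm-o$ and $x-a_\pm-u$ are cheap, and*
$$N(a_\pm-o)+1+N(x-a_\pm-u)\le R+N(x)-2\varepsilon.$$

**Proof.** Suppose that $x$ is in the near part. Since $Rv\pm w$ is cheap and $e(v)=0$, the arc has length at most

$$\psi(x-o)+\varepsilon=R+N(x)-e(x)+\varepsilon.$$

So it suffices to show that $e(x)\ge3\varepsilon$. If $x=\pm w+tv$, then $e(x)\ge e(\pm w)-2t\ge6\varepsilon$. Otherwise $x=\pm sw-(1-s)Rv$ with $0\le s\le1$. For $s\ge\frac12$, subadditivity gives $e(x)\ge s\,e(\pm w)\ge3\varepsilon$. For $s\le\frac12$, we have

$$e(x)\ge-2\psi(x)\ge R-N(w)\ge3\varepsilon.$$

Now suppose that $x$ is in the far part. The two vectors are cheap by the choices of $t_0$ and $R$. Hence the left side of the claimed inequality is at most

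$$\psi(x-o)-\psi(u)+1+2\varepsilon=R+\psi(x)-2\varepsilon\le R+N(x)-2\varepsilon.$$

**q.e.d.**

Next we identify the pairs of points for which the length formula survives the planting. Put

$$\Omega:=\{(x_1,x_2)\in\mathbb R^2\mid x_1\ge-w_1,\ x_2\ge-w_2\}.$$

Call a pair $(x,y)$ of points of $\mathbb R^2$ *clear* if one of the following holds:

- **(i)** Both points lie in $\Omega$, or both lie in $-\Omega$.
- **(ii)** $y=a_\pm$, and $y-x$ has positive coordinates.
- **(iii)** $x=a_\pm+u$, and $y-x$ has positive coordinates.

**Lemma 4.2.** *For large $n$, the event $E_+\cap E_-$ has positive probability. Conditioned on it, every clear pair $(x,y)$ satisfies*

$$\tfrac1n\,d\bigl(\omega([nx]),\omega([ny])\bigr)\longrightarrow N(y-x)\qquad\text{in probability.}$$

**Proof.** Each of $E_\pm$ prescribes a single pattern, and they have the same probability $\beta_n$. By (1) and the choice of $\kappa$,

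$$2^{-\kappa n}=o(\beta_n^2).$$

Call two sets *separated* if their projections to some axis are at least $\kappa n$ apart. By Proposition 1.5, events that depend on separated boxes are independent up to an error $o(\beta_n^2)$.

By the choice of $b$, for large $n$ we have

$$\begin{aligned}J_+&\subset\{x_1\le-(w_1+\kappa+\tfrac12)n,\quad x_2\ge(w_2+\kappa+\tfrac12)n\},\\ J_-&\subset\{x_1\ge(w_1+\kappa+\tfrac12)n,\quad x_2\le-(w_2+\kappa+\tfrac12)n\}.\end{aligned}$$

In particular, $J_+$ and $J_-$ are separated, and $\mathbb P(E_+\cap E_-)=(1+o(1))\beta_n^2$.

In case (iii), replace $[nx]$ by the corner $[na_\pm]+u_n$. This changes distances by $o(n)$. Let $J$ be the box spanned by our two lattice points. Fix $\eta>0$, and let $B$ be the event that the distance between their images differs from $nN(y-x)$ by more than $\eta n$. Then $B$ depends on $J$, and $\mathbb P(B)\to0$ by the length formula. It therefore suffices to prove

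$$\mathbb P(E_+\cap E_-\cap B)\le4|Q|\,\beta_n^2\,\mathbb P(B)+o(\beta_n^2). \tag{5}$$

Suppose that $x,y\in\Omega$. Then $J_+$ lies to the left of the box spanned by $J$ and $J_-$, and is separated from it. Also, $J_-$ lies below $J$ and is separated from it. Two applications of Proposition 1.5 give (5). If $x,y\in-\Omega$, then $J_-$ lies to the right of the box spanned by $J$ and $J_+$, and $J_+$ lies above $J$. Both pairs are separated, and (5) follows in the same way.

In cases (ii) and (iii), the box spanned by $J$ and $J_\pm$ is separated from $J_\mp$. For the sign $+$, it lies to the left of $J_-$ in case (ii) and above it in case (iii). For the sign $-$, it lies below $J_+$ in case (ii) and to its right in case (iii). Hence

$$\mathbb P(E_+\cap E_-\cap B)=\beta_n\,\mathbb P(E_\pm\cap B)+o(\beta_n^2).$$

The boxes $J$ and $J_\pm$ meet corner to corner, so Observation 1.4 gives (5). **q.e.d.**

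**Proof of Condition (3.1.3).** Choose a finite set $P_0\subset P$ that is $\varepsilon/(8L)$-dense in the $\ell^1$-metric.

Every point of $P$ has the form $sw+tv$ with $|s|\le1$. Such a point lies in $\Omega$ if $t\ge0$, and in $-\Omega$ if $t\le0$. The points $0$ and $\pm w$ lie in both sets. Hence the pairs $(o,0)$ and $(0,x)$ are clear for all $x\in P$. If $x$ is in the near part, the endpoints of each straight piece of the arc from $o$ to $x$ form a clear pair. If $x$ is in the far part on side $\pm$, then $(o,a_\pm)$ and $(a_\pm+u,x)$ are clear by Lemma 4.1.

Apply Lemma 4.2 to the finitely many such pairs with $x\in P_0$. We obtain, for each large $n$, a flat in $E_+\cap E_-$ on which the length formula holds for all of them with error $o(n)$. In this flat, the lower left and upper right corners of $J_\pm$ are at distance $|h_n|\le n$. Normalize the flat so that $\overline{\omega([no])}=1$.

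For $x\in P_0$, put $y:=\omega([nx])$. Then

$$d(1,z)+d(z,y)=\bigl(R+N(x)\bigr)n+o(n),$$

whereas Lemma 4.1 and the triangle inequality give

$$d(1,y)\le\bigl(R+N(x)-2\varepsilon\bigr)n+o(n).$$

By (2), each $g_i$ lies within distance $\varepsilon n/8+O(1)$ of one of these vertices $y$. Therefore, for large $n$,

$$d(1,z)+d(z,g_i)-d(1,g_i)\ \ge\ 2\varepsilon n-\tfrac14\varepsilon n-o(n)\ \ge\ \varepsilon n.$$

**q.e.d.**
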